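\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath}
\def\Spec{{\rm Spec}}
\def\calO{{\mathcal O}}
\def\calX{{\mathcal X}}
\def\calY{{\mathcal Y}}
\def\calZ{{\mathcal Z}}
\def\gtM{{\mathfrak M}}
\def\gta{{\mathfrak a}}
\def\gtm{{\mathfrak m}}
\def\gtp{{\mathfrak p}}
\def\bbA{{\mathbb A}}
\def\bbG{{\mathbb G}}
\def\bbP{{\mathbb P}}
\def\bbT{{\mathbb T}}
\def\bbZ{{\mathbb Z}}
\def\veps{\varepsilon}
\newtheorem{theor}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{exam}[subsubsection]{Example}

\begin{document}

\title{Semistable reduction by stacks with finite stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Semistable reduction, resolution of singularities, algebraic stacks.}
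\begin{abstract}
We prove the semistable reduction conjecture, in all dimensions and characteristics, with models that are algebraic stacks with finite diagonal. We also resolve quasi-projective schemes over a field or over $\bbZ$ by such stacks, without changing the smooth locus.
\end{abstract}
\maketitle

\section{Introduction}
In \cite{TT}, M. Temkin and I. Tyomkin developed Ferrand pushouts as a tool for composing valuations, with a view to proving Nagata's compactification theorem by Riemann--Zariski spaces. The existence problem they left open was solved in the quasi-separated case in \cite{AHHR}. Nagata's theorem gives no control over the singularities at the boundary. In this paper we use valuations to construct compactifications whose boundary is as good as in characteristic zero, at the price of allowing finite stabilizers on it. Given a dense open $U$ in a reduced stack $X$, we call a morphism $X'\to X$ a {\em $U$-modification} if it is proper with finite diagonal, it is an isomorphism over $U$, and $X'$ is reduced with $U$ dense in it.

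\subsection{Motivation}
Let $X$ be a smooth projective variety over a complete discretely valued field $K$. The semistable reduction conjecture predicts that $X$ has a proper semistable model over a finite extension of $K$. This is a theorem for curves \cite{DM} and in residue characteristic zero \cite{KKMS}. For a recent statement of the open problem see \cite[Question~4]{DMY}. In mixed characteristic, even the existence of a regular model is known in general only for $\dim X\le 2$, see \cite{CP}.

The available substitutes change $X$. De Jong \cite{dJ96} replaces it by an alteration, and Hartl \cite{Har} by an \'etale covering of the associated rigid space. Dividing a Galois alteration \cite{dJ97} by its group produces a stack, but its generic fiber is a modification of $X$ with nontrivial stabilizers, and in equal characteristic a purely inseparable extension intervenes as well. Rydh \cite{Ryd} lists a stacky semistable reduction among the goals of his program on wild ramification. We prove a theorem of this kind in which the generic fiber is $X$ itself.

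\subsection{Main results}

\subsubsection{Semistable reduction}
By Theorem~\ref{ssth}, for any $X$ and $K$ as above there are a finite extension $L/K$ and a proper $\calO_L$-stack $\calX$ with finite diagonal, such that $\calX_L=X_L$ and $\calX$ is smooth-locally isomorphic to
$$\Spec(\calO_L[x_1,\dots,x_r]/(x_1\cdots x_r-\pi_L)).$$
There is no assumption on the dimension, on the characteristics or on the residue field.

\subsubsection{Resolution and compactification}
Let $\Lambda$ be a field or an excellent Dedekind domain, $X$ an integral quasi-projective $\Lambda$-scheme, and $U\subseteq X$ a dense open that is smooth over $\Lambda$. Theorem~\ref{resth} provides a regular $U$-modification of $X$ in which the complement of $U$ is a strict normal crossings divisor. Thus every smooth quasi-projective $\Lambda$-scheme has a regular stacky compactification with normal crossings boundary, and every smooth projective variety over a number field has a regular proper stacky model over the ring of integers. Theorem~\ref{famth} treats families over a base of arbitrary dimension.

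\subsubsection{The method}
Fibering $X$ in curves, as de Jong does, forces one to blow up the generic fiber. We fiber the ambient affine space instead, and make the whole construction equivariant for a group of small translations. The closure of $X$ is then transversal to the orbits, so it inherits the local structure of the ambient model. Equivariance rules out alterations of the base, and we replace them by a moduli stack of stable modifications. The next step of the induction therefore concerns a relative curve which is itself a stack, possibly with non-reduced stabilizers. Our main technical result, Theorem~\ref{stabth}, is a stable modification theorem for such curves.

\begin{rem}
(i) Our stacks may be wild and need not be Deligne--Mumford, see Example~\ref{alphaexam}. We do not prove the conjecture with models that are schemes.

(ii) Perry and Schreieder \cite{PS} sketch a proof of resolution of singularities over perfect fields whose characteristic is large relative to the dimension. They also report an anonymous Lean proof in arbitrary positive characteristic, which we have not examined. We use neither, and claim no priority for the existence of a resolution over a field. The point of our results is semistability and the mixed characteristic case. Stacky semistable reduction for morphisms that are already toroidal is due to Molcho \cite{Mol}.

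(iii) Several ingredients have clear ancestors. Towers of nodal curves come from \cite{dJ96,dJ97}. Theorem~\ref{stabth} is modelled on Temkin's theorem \cite{Tem}, as is the use of Riemann--Zariski spaces in its proof. Its moduli problem is a variant of the branchvarieties of \cite{AK}. Lemma~\ref{cutlem} follows the uniformization of Abhyankar valuations in \cite{KK}, and maximally complete fields were used for stable reduction in \cite{vdP}. The computation in \S\ref{transsec} is related to N\'eron's smoothening and to \cite{Elk}.
\end{rem}

\subsection{Plan of the paper}
Section~\ref{prelimsec} fixes the terminology and recalls known facts. In Section~\ref{valsec} we construct the stable model of a stacky projective line over a valuation ring, and in Section~\ref{famsec} we put these models in families. Section~\ref{towersec} passes from lines to arbitrary smooth morphisms. The main theorems are deduced in Section~\ref{lastsec}.

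\section{Preliminaries}\label{prelimsec}

\subsection{Stacks}

\subsubsection{Conventions}
We fix a ring $\Lambda$, which is a field or an excellent Dedekind domain. Stacks are algebraic with quasi-compact and separated diagonal. They are of finite type over $\Lambda$, except for moduli stacks and for stacks over valuation rings. A {\em chart} is a smooth morphism from a scheme, and local properties are tested on charts. A normal crossings divisor is {\em strict} if its irreducible components are regular.

A {\em pair} $(S,U)$ is a normal stack with a dense open substack. The preimage of $U$ in a stack over $S$ is often denoted by $U$ too. Compositions of $U$-modifications are $U$-modifications. Any two are dominated by a third, namely the closure of $U$ in their fiber product.

\subsubsection{Degrees}\label{degsec}
A noetherian stack with finite diagonal admits a finite surjective morphism from a scheme \cite[Theorem~2.7]{EHKV}. By approximation, so does a finitely presented stack with finite diagonal over a valuation ring. Let $E$ be an integral proper one-dimensional stack with finite diagonal over an algebraically closed field $k$. We define the degree of a line bundle on $E$ by pulling it back to a fixed finite cover by an integral curve. Only the sign will matter. It can be computed on any proper curve, over any extension of $k$, that dominates $E$.

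\subsection{Nodal morphisms}

\subsubsection{The definition}
Let $(S,U)$ be a pair. A morphism $C\to S$ is {\em nodal} if $C$ is covered by charts, each of which is smooth over a scheme
$$\Spec(\calO_B[x,y]/(xy-g)),$$
where $B$ is a chart of $S$ and $g$ is invertible over $U$. Smooth morphisms are nodal. A nodal morphism is flat, it is smooth over $U$, and its source is normal. The notion is stable under base change by morphisms of pairs. A composition of nodal morphisms is called {\em pluri-nodal}.

\begin{lem}\label{torlem}
Assume that $S$ is regular, $S\setminus U$ is a normal crossings divisor, and $X\to S$ is pluri-nodal. Then there is a projective $U$-modification $X'\to X$ such that $X'$ is regular, $X'\setminus U$ is a strict normal crossings divisor, and $X'\to S$ is log smooth.
\end{lem}
\begin{proof}
The log structure of a log regular scheme consists of the functions that are invertible on its trivial locus, and a log smooth scheme over a log regular one is log regular \cite[8.2, 11.6]{Kat}. So if $B$ is log regular with trivial locus $U$, then $g$ belongs to its log structure, and $xy=g$ is log smooth over $B$ with trivial locus $U$. By induction, $X$ is log regular and log smooth over $S$.

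A log regular scheme can be made regular, with normal crossings boundary, by log blow-ups that are functorial for smooth morphisms \cite[\S3.4]{IT}. By functoriality they descend from charts to $X$. Blowing up the multiple loci of the boundary, in order of decreasing multiplicity, makes it strict. All these blow-ups are log \'etale.
\end{proof}

\subsection{Models over a valuation ring}\label{modelsec}
Let $V$ be a valuation ring, of any nonzero height, whose fraction field $K$ is algebraically closed. We write $\gtm$ for its maximal ideal, $k$ for its residue field and $\Gamma=|K^\times|$ for its value group.

\subsubsection{Reduced fibers}\label{redsec}
Let $W$ be a flat $V$-scheme of finite presentation with smooth generic fiber. We use two standard facts.

(R1) The normalization of $W$ is finite and finitely presented over $W$, and has reduced special fiber. This is the reduced fiber theorem \cite[Theorem~$2.1'$]{BLR}; see also \cite[\S3]{Tem}.

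(R2) Assume that $W_k$ is reduced, and let $\calO$ be the local ring of $W$ at a point of $W_k$, or its strict henselization. The localizations of $\calO$ at the minimal primes of $\calO/\gtm\calO$ are valuation rings with value group $\Gamma$. An element of $\calO\otimes_VK$ lies in $\calO$ if and only if it lies in each of them. In particular, $\calO$ is normal.

\subsubsection{Trees}
Set $P=\bbP^1_V$. A {\em vertex} is an extension of the valuation of $K$ to the function field of $P_K$ whose residue field is transcendental over $k$. Each vertex $v$ is the Gauss valuation of some coordinate, so it defines a smooth model $P_v$ of $P_K$. The vertices form a $\Gamma$-tree, rooted at the vertex $o$ with $P_o=P$. A {\em vertex set} is a finite set $\Sigma$ of vertices that contains $o$ and is closed under medians. Let $T_\Sigma$ be the closure of $P_K$ in $\prod_{v\in\Sigma}P_v$.

Classically, the $T_\Sigma$ are precisely the proper flat nodal models of $P_K$ that dominate $P$, and $\Sigma$ is the set of components of the special fiber. The {\em valence} of $v\in\Sigma$ is the number of nodes on its component. For a suitable coordinate $z$, the local ring at a closed point of $T_\Sigma$ is
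$$V[z]_{(\gtm,z)}\qquad\text{or}\qquad V[z,a/z]_{(\gtm,z,a/z)}.$$
We call such a point a {\em cell} of $\Sigma$, and identify it with the open {\em disc} $|z|<1$ or the open {\em annulus} $|a|<|z|<1$. A vertex lies in a cell if it is centered at that point. The disc above is {\em attached} at the vertex $|z|=1$. The vertices $|z|=r$ with $|a|<r<1$ form the {\em axis} of the annulus. Every other vertex of the annulus lies in a {\em side disc}, that is, a disc contained in the annulus and attached at a point of the axis.

\section{Stacky lines over a valuation ring}\label{valsec}
Keep the notation of \S\ref{modelsec}. Throughout this section, $C\to P$ is a proper finitely presented morphism with finite diagonal, which is an isomorphism over $K$.

\subsection{Good cells}

\subsubsection{The models $C_\Sigma$}\label{csigmasec}
Let $C_\Sigma$ be the normalization of the closure of $P_K$ in $C\times_PT_\Sigma$. By \S\ref{redsec}, it is the only flat $V$-stack, finite over $C\times_PT_\Sigma$, that has generic fiber $P_K$ and reduced special fiber.

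Let $E$ be a component of the special fiber of $C_\Sigma$. A generic point of its preimage in a chart defines a valuation of the function field of the chart, and its residue field has the largest possible transcendence degree over $k$. By Abhyankar's inequality, its restriction to the function field of $P_K$ is a vertex, the {\em vertex of $E$}. The finitely many vertices of the components of $C_{\{o\}}$ are called {\em old}. The root is old. A vertex set is {\em admissible} if it contains all old vertices.

\begin{lem}\label{admlem}
The morphism $C_\Sigma\to T_\Sigma$ is quasi-finite if and only if $\Sigma$ is admissible. In this case it is bijective on geometric points. The component $E_v$ over $v\in\Sigma$ is then contracted to a point of $C$ if and only if $v$ is not old.
\end{lem}
\begin{proof}
A component with vertex $v$ is contracted in $T_\Sigma$ if and only if $v\notin\Sigma$, and it is contracted in $C$ if $v$ is not old. It cannot be contracted in both. Moreover, $C_\Sigma\to C_{\{o\}}$ is surjective, so every old vertex is the vertex of a component that is not contracted in $C$. This proves the first assertion, and reduces the last one to bijectivity.

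Choose a finite surjection $Z\to C_\Sigma$ from a scheme, so that $Z$ is finite over $T_\Sigma$. Over a strict henselization $\calO$ of $T_\Sigma$, both $Z$ and $Z\times_{C_\Sigma}Z$ are disjoint unions of local schemes. Hence $C_\Sigma\times_{T_\Sigma}\Spec(\calO)$ splits into open and closed pieces, one for each point of its closed fiber. By flatness, each piece meets the generic fiber $\Spec(\calO\otimes_VK)$. The latter is connected because $\calO$ is a normal domain, so there is only one piece.
\end{proof}

\subsubsection{The definition}
Let $R$ be a disc or an annulus containing no old vertex. Then $R$ is a cell of some admissible $\Sigma$, and there is a unique point $c_R\in C_\Sigma$ over it. The localization of $C_\Sigma$ over $R$ does not depend on $\Sigma$. We call a disc $R$ {\em good} if the special fiber is smooth at $c_R$. We call an annulus $R$ {\em good} if the special fiber has an ordinary double point at $c_R$, that is, its charts are \'etale-locally $\{xy=0\}\times\bbA^r$. Both conditions are smooth-local, so they can be checked at any one point of a chart over $c_R$. Cells containing an old vertex are not good. A vertex set is {\em good} if all its cells are.

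Since the special fibers are reduced, all but finitely many of the discs attached at a given vertex are good.

Assume that $\Sigma$ is admissible and all its cells adjacent to $v\in\Sigma$ are good. Then $E_v$ is smooth, and the special fiber has near $E_v$ a dualizing line bundle $\omega$, whose pullback to a chart $W$ is $\omega_{W_k}\otimes(\det\Omega_{W/C_\Sigma})^{-1}$. Its restriction to $E_v$ is the canonical bundle of $E_v$ twisted by the nodes. We denote the degree of this restriction by $d_v$. The smooth stack $E_v$ does not depend on $\Sigma$, since enlarging $\Sigma$ changes $E_v$ by a finite birational morphism. Thus $d_v$ depends only on $v$ and on the set of nodes on $E_v$, and it decreases when a node is removed.

\subsection{Annuli}

\begin{lem}\label{annlem}
Let $R=\{|a|<|z|<1\}$ be a good annulus, and $\xi$ a generic point of the preimage of $c_R$ in a chart.

(i) The strict henselization $\calO$ of the chart at $\xi$ is that of $V'[x,y]/(xy-b)$ at the node. Here $V'$ is a valuation ring that is ind-smooth over $V$, and $0\ne b\in\gtm$. Moreover, $z/x^e$ is a unit and $|a|=|b|^e$ for some $e\ge1$.

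(ii) Let $v$ be a vertex on the axis. The two annuli into which $v$ cuts $R$ and all side discs at $v$ are good. With these two nodes on $E_v$ one has $d_v=0$.
\end{lem}
\begin{proof}
(i) Lift a separating transcendence basis of $k(\xi)/k$ to functions $t_1,\dots,t_r$. They make the chart a nodal curve near $\xi$ over the Gauss valuation ring of $K(t)$. Let $V'$ be the strict henselization of this ring. By \cite[Tag:0CBY]{stacks} we get an equation $xy=b$ with $b\in V'$. We have $b\neq0$ since the generic fiber is smooth, and we may take $b\in V$ since the value group of $V'$ is $\Gamma$.

Label the branches of the special fiber so that $z$ does not vanish identically on the branch $y=0$, and let $e$ be its order there. The element $z/x^e$ is invertible in $\calO\otimes_VK$ and is a unit at the generic point of this branch. Either it or its inverse is integral at the generic point of the other branch, and hence lies in $\calO$ by (R2). Its restriction to the first branch is a unit, so it is a unit of $\calO$. Since $a/z$ is a unit at the generic point of the second branch, $|a|=|b|^e$.

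(ii) Write $v$ as $|z|=|c|^e$ with $|b|<|c|<1$. The blow-up of $(x,c)$ has nodal special fiber and is finite over the blow-up of $(z,c^e)$. So it is the pullback of $C_{\Sigma\cup\{v\}}$. Its exceptional curve is a projective line with two rational nodes, which proves all the claims.
\end{proof}

\begin{lem}\label{cutlem}
Let $z$ be a coordinate on $P$, and let $\{r\in\Gamma: r\le1\}=I\sqcup J$, where $I<J$ and $1\in J$. If $I\neq\emptyset$, there are $\alpha\in I$ and $\beta\in J$ such that the annulus $\alpha<|z|<\beta$ is good. If $I=\emptyset$, the disc $|z|<\beta$ is good for all sufficiently small $\beta$.
\end{lem}
\begin{proof}
Extend the valuation to $K(z)$ so that $I<|z|<J$, and then to an algebraic closure $L$. The residue field of $L$ is $k$. By properness, we get a morphism $\Spec(\calO_L)\to C_{\{o\}}$. Choose an integral affine chart $W\to C_{\{o\}}$ whose image contains the image of the closed point. Let $r$ be its relative dimension and $F$ its function field.

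The pullback of $W$ to $\calO_L$ is smooth. Its local ring at a generic point of the special fiber is therefore a valuation ring with the value group of $L$, and with residue field of transcendence degree $r$ over $k$. Restrict this valuation to $F$, over which the fraction field is algebraic. Then $|F^\times|/\Gamma$ has rational rank one, and the residue field $k_F$ has transcendence degree $r$. The center of $\calO_F$ on $W$ also has transcendence degree $r$, because $W\times_{C_{\{o\}}}\Spec(k)\to W$ is quasi-finite.

As ${\rm tr.deg.}(F/K)=r+1$, Abhyankar's inequality is an equality. Hence $k_F/k$ is finitely generated and $|F^\times|/\Gamma\cong\bbZ$. Choose $y\in F$ whose value generates this group, normalized so that $z=uy^e$ with $e\ge1$ and $u\in\calO_F^\times$. Let $t_1,\dots,t_r$ lift a separating transcendence basis of $k_F/k$. The finite extension $F/K(y,t)$ has trivial ramification index and separable residue extension. It has no defect, by the generalized stability theorem \cite[Theorem~1.1]{Kuh}: a function field without transcendence defect over a defectless valued field is defectless. Thus $\calO_F$ is a localization of an \'etale algebra over the valuation ring of $K(y,t)$.

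The latter ring is the filtered union of the local rings
$$V[t,y/b,a/y]_{(\gtm,\,y/b,\,a/y)},\qquad |a|<|y|<|b|,$$
where $a,b\in K$, and $a=0$ precisely when $I=\emptyset$. So $\calO_F$ is a filtered union of local rings $A_{a,b}$ that are essentially \'etale over them. For all $a,b$ far enough in this system, $A=A_{a,b}$ has fraction field $F$ and contains $\calO(W)$ and $u^{\pm1}$. Moreover, $|b|\le1$, and the region $R=\{|a|^e<|z|<|b|^e\}$ contains no old vertex. When $a=0$, we take $R$ to be the disc $|z|<|b|^e$.

Let $\Sigma$ be an admissible vertex set with cell $R$. The formulas
$$z/b^e=u(y/b)^e,\qquad a^e/z=u^{-1}(a/y)^e$$
show that $A$ dominates the local ring of $R$, and that the maximal ideal of $R$ generates an ideal whose radical is the maximal ideal of $A$. Since $A$ is normal, we obtain a birational morphism from $\Spec(A)$ to the chart $W\times_{C_{\{o\}}}C_\Sigma$. The closed point is a generic point of its fiber, and its residue field is algebraic over that of its image, even over that of its image in $W$. So the morphism is quasi-finite there. By Zariski's main theorem, $A$ is a local ring of this chart, and hence $R$ is good.
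\end{proof}

\subsection{Existence of good vertex sets}
Recall that $K$ has a maximal immediate extension. It is algebraically closed and spherically complete, that is, every chain of discs has a common point \cite{Kap}.

\begin{prop}\label{existprop}
If $K$ is spherically complete, then a good vertex set exists.
\end{prop}
\begin{proof}
Call a disc {\em resolvable} if finitely many vertices in it cut it into good cells. It suffices to prove that each disc $R_0$ attached at $o$ is resolvable. If not, choose a maximal chain of non-resolvable discs in $R_0$. Choose a coordinate $z$ on $P$ that vanishes at a common point of the chain. Every member of the chain is then of the form $D(r)=\{|z|<r\}$.

Let $J$ consist of $1$ and of those $r<1$ for which the annulus $r<|z|<1$ can be cut into good annuli by vertices on its axis. By Lemma~\ref{annlem}(ii), $J$ is closed upwards, and by Lemma~\ref{cutlem} its complement is empty. Applying that lemma once more, we find $1=r_0>r_1>\dots>r_n$ such that the annuli $r_{i+1}<|z|<r_i$ are good and so are the discs $D(r)$ with $r\le r_n$.

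If $D(r)$ is not resolvable, then $r>r_n$. The vertices $|z|=r_i$ with $r_i<r$ cut $D(r)$ into good annuli, the good disc $D(r_n)$, and discs not containing $0$, almost all of which are good. So at some vertex $|z|=r_i<r$ there is attached a non-resolvable disc not containing $0$. Take such a disc $D'$ with $r_i$ as small as possible. Then $D'$ is contained in every member of the chain, and is not a member itself. This contradicts maximality.
\end{proof}

\subsection{Contractions}

\begin{lem}\label{vallem}
Let $\Sigma$ be good and let $v\in\Sigma$ be a vertex of valence $n$ that is not old. Then $d_v\ge0$ if $n=2$, and $d_v>0$ if $n\ge3$.
\end{lem}
\begin{proof}
The component $E_v$ maps to a point of $C$. Let $\xi$ be a generic point of the preimage of this point in a chart $W$ of $C$. Then $E_v\times_C\Spec(\calO_{W,\xi})$ is a regular proper curve over $k(\xi)$. Each of its connected components $F$ surjects onto $E_v$, so it contains at least $n$ points over nodes. The pullback of $\omega$ is $\omega_F$ twisted by these points, and its degree is at least $(n-2)h^0(\calO_F)$.
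\end{proof}

\begin{lem}\label{contrlem}
Let $R$ be a cell of an admissible set $\Sigma$. Let $\Sigma'\supsetneq\Sigma$ be obtained by adding vertices in $R$, and assume that all cells of $\Sigma'$ in $R$ are good.

(i) If $R$ is a good disc, then $d_v<0$ for some $v\in\Sigma'\cap R$.

(ii) Assume that $\Sigma'\cap R=\{v\}$. If $R$ is a disc and $d_v<0$, or $R$ is an annulus and $d_v\le0$, then $R$ is good.
\end{lem}
\begin{proof}
Let $W$ be a chart of $C_\Sigma$, $\xi\in W$ a generic point of the preimage of $c_R$, and $\pi\colon W'\to W$ the pullback of $C_{\Sigma'}$. The ring $\calO=\calO_{W_k,\xi}$ is reduced and one-dimensional. Denote its residue field by $\kappa$. The pullback $Y$ of $W'_k$ to $\calO$ is the union of the normalization $\Spec(\tilde\calO)$ and a proper curve $E$ over $\kappa$. They meet transversally along $N=\Spec(\tilde\calO/{\rm rad}\,\tilde\calO)$. Set $\delta={\rm length}_\calO(\tilde\calO/\calO)$ and $\beta=\deg_\kappa N$. We claim that
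\begin{equation}\label{degeq}
\deg_\kappa(\omega|_E)=2\delta-\beta.
\end{equation}

First, the cone of $\calO\to R\Gamma(Y,\calO_Y)$ has finite length cohomology and Euler characteristic zero. To see this, descend $\pi$ to a morphism of flat schemes over a noetherian local subring of $V$, which is an isomorphism over the fraction field. Dominate this subring by a discrete valuation ring whose residue field is an extension of $k$. Such an extension does not change the lengths in question, so we may assume that the base is a discrete valuation ring. Then the cone of $\calO_W\to R\pi_*\calO_{W'}$ has finite length cohomology at $\xi$. Our cone is its derived reduction modulo a uniformizer, so its Euler characteristic vanishes.

The exact sequence $0\to\calO_E(-N)\to\calO_Y\to\tilde\calO\to0$ now gives $\delta=-\chi(\calO_E(-N))$. By Riemann--Roch, this equals $\beta+\frac12\deg\omega_E$. Since $\omega|_E\cong\omega_E(N)$, we obtain \eqref{degeq}.

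The left side of \eqref{degeq} is a linear combination, with positive coefficients, of the $d_v$ with $v\in\Sigma'\cap R$. If $R$ is a good disc, the right side is $-1$, which proves (i). In general $\calO\subseteq\kappa+{\rm rad}\,\tilde\calO$, so $\delta\ge\beta-1$. Therefore $2\delta<\beta$ forces $\beta=1$ and $\delta=0$, and then $W_k$ is smooth at $\xi$. If $R$ is an annulus, then $N$ has at least two points, and $2\delta\le\beta$ forces $\beta=2$ and $\delta=1$. In this case $\calO$ is the fiber product over $\kappa$ of two discrete valuation rings with residue field $\kappa$, so $W_k$ has an ordinary double point at $\xi$. This proves (ii).
\end{proof}

\subsection{Stable vertex sets}
A good vertex set is called {\em stable} if each of its vertices $v$ that is not old satisfies $d_v\ge0$, with strict inequality when $v$ has valence two. This is a condition on the special fiber, so it is preserved by extensions of $V$.

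\begin{theor}\label{valth}
There is at most one stable vertex set, and there is one if $K$ is spherically complete.
\end{theor}
\begin{proof}
By Lemma~\ref{vallem}, a vertex of a good set that violates stability has either valence one and $d_v<0$, or valence two and $d_v=0$. By Lemma~\ref{contrlem}(ii), the set stays good when this vertex is removed. So existence follows from Proposition~\ref{existprop}.

Let $\Sigma$ be stable. We first show that a good disc $D$ contains no vertex of $\Sigma$. Otherwise, let $u$ be the vertex of $\Sigma\cap D$ nearest to the root, $u'\in\Sigma$ its neighbor in the direction of the root, and $w$ the vertex at which $D$ is attached. Suppose that $w\neq u'$. Then $w$ lies on the axis of the good annulus between $u'$ and $u$. By Lemma~\ref{annlem}(ii), the set $(\Sigma\setminus D)\cup\{w\}$ is good. In it $w$ has $d_w<0$, since only one of its two nodes remains. By Lemma~\ref{contrlem}(ii), the disc attached at $u'$ and containing $D$ is good. Replacing $D$ by this disc, we may assume that $w=u'$. Then $D$ is a cell of $\Sigma\setminus D$, and Lemma~\ref{contrlem}(i) contradicts stability.

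Now let $\Sigma'$ be any good set, and suppose that $v\in\Sigma\setminus\Sigma'$. Side discs of good annuli are good. So, by the previous paragraph, $v$ lies on the axis of an annulus of $\Sigma'$, and the side discs at $v$ contain no vertex of $\Sigma$. Hence $v$ is not old, and in $C_\Sigma$ the nodes on $E_v$ are among the two nodes of Lemma~\ref{annlem}(ii). Thus either $d_v<0$, or $v$ has valence two and $d_v=0$. This is impossible, so $\Sigma\subseteq\Sigma'$, and uniqueness follows.
\end{proof}

\begin{lem}\label{genlem}
Let $\Sigma$ be stable and let $\gtp\neq0$ be a prime ideal of $V$. Then the pullbacks of $T_\Sigma$ and $C_\Sigma$ to $V_\gtp$ are the models defined by a stable vertex set over $V_\gtp$.
\end{lem}
\begin{proof}
They are the models defined by an admissible set, by \S\ref{csigmasec} and Lemma~\ref{admlem}. Every point over $\gtp$ specializes to a point over $\gtm$. So Lemma~\ref{annlem}(i) shows that the singular points of the fiber of $C_\Sigma$ over $\gtp$ are ordinary double points, and that they are exactly the points over the nodes of $T_\Sigma$. Hence this set is good.

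Let $E$ be a component over $\gtp$ that is contracted in $C$. The special fiber of its closure is the union of the $E_v$, where $v$ runs over a connected subtree $\Sigma_E$ of $\Sigma$. These are contracted in $C$ as well. Computing on a finite cover of the closure that is flat over $V/\gtp$, we see that $\deg(\omega|_E)$ is a combination with positive coefficients of the $d_v$ with $v\in\Sigma_E$. So it is nonnegative. If it is zero, all $v\in\Sigma_E$ have valence one, by stability and Lemma~\ref{vallem}. As $o\notin\Sigma_E$, the subtree $\Sigma_E$ is then a single vertex, and $E$ contains only one node.
\end{proof}

\section{Stable modification in families}\label{famsec}

\subsection{The statement}

\begin{theor}\label{stabth}
Let $(S,U)$ be a pair, $P\to S$ a $\bbP^1$-bundle, and $C\to P$ a $U$-modification. Then there exist a normal $U$-modification $S'\to S$, a $U$-modification $C'\to C$, and a nodal $S$-morphism $C'\to S'$.
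\end{theor}

The stabilizers of $S$ are arbitrary here. This is what will make the construction equivariant.

\subsection{The moduli stack}

\subsubsection{The definition}
For an $S$-scheme $B$, let $\gtM(B)$ be the groupoid of the following data: a prestable curve $T\to B$ of genus zero, a $B$-morphism $T\to P_B$, and a finite morphism $D\to C\times_PT$ such that $D$ is flat and finitely presented over $B$. Prestable curves form an algebraic stack, and morphisms $T\to P_B$ form a separated algebraic space \cite[Tags:0E6S,0D1C]{stacks}. The choices of $D$ form an algebraic stack with quasi-affine diagonal, by \cite{Lie} or \cite[Theorem~2]{HR}. All three are locally of finite presentation. So $\gtM$ is an algebraic stack, locally of finite type over $S$, with quasi-compact and separated diagonal. Its stabilizers over $S$ are affine, as are the automorphism groups of curves of genus zero.

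The locus in $\gtM_U$ where $D\to T\to P$ are isomorphisms is open and isomorphic to $U$. Let $\gtM_0$ be its reduced closure in $\gtM$. A geometric point of $\gtM_0$ is {\em stable} if the following conditions hold:

(a) $D\to T$ is quasi-finite and bijective on points;

(b) $D$ is smooth over the smooth points of $T$, and has ordinary double points over the nodes of $T$;

(c) on each component of $D$ that is contracted in $C$, the degree of $\omega$ is nonnegative, and it is positive if the component contains exactly two nodes.

\subsubsection{Valuative description}\label{valdescsec}
Let $V$ be as in \S\ref{modelsec}, and let $\Spec(V)\to S$ take the generic point to $U$. By \S\ref{csigmasec} and Lemma~\ref{admlem}, the extensions of $\Spec(K)\to U$ to an $S$-morphism $\Spec(V)\to\gtM_0$ with stable closed point are the data $(T_\Sigma,C_\Sigma)$ with $\Sigma$ stable. By Theorem~\ref{valth}, such an extension is unique, and it exists after enlarging $V$.

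\begin{lem}
The stable points form an open substack $\gtM_{\rm st}\subseteq\gtM_0$.
\end{lem}
\begin{proof}
Stability is a constructible condition. Indeed, over an integral base we may make a dominant base change of finite type and shrink, so that the components and singular loci of the fibers of $D$ and $T$ spread out to flat families. Then the incidences, the types of singularities, the dimensions of images in $C$ and the degrees of $\omega$ are constant over a dense open.

It remains to show that a generization $s'$ of a stable point $s$ is stable. Composing a valuation from $U$ to $s'$ with one from $s'$ to $s$, and extending the result, we get a morphism $\Spec(V)\to\gtM_0$ as in \S\ref{valdescsec}. Its closed point maps to $s$, and some prime $\gtp$ maps to $s'$. Points of $U$ are stable, so Lemma~\ref{genlem} finishes the proof.
\end{proof}

\begin{lem}\label{properlem}
The morphism $\gtM_{\rm st}\to S$ is a $U$-modification.
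\end{lem}
\begin{proof}
The construction commutes with smooth base change, so we may assume that $S$ is an integral affine scheme. Every point of $\gtM_{\rm st}$ is the center of an extension of some valuation $w$ of the function field of $S$. By uniqueness in \S\ref{valdescsec}, the point depends only on $w$. If $w$ is centered on $U$, the point lies in $U$. Thus $\gtM_{\rm st}\to S$ is an isomorphism over $U$.

Next we prove quasi-compactness. Let $w$ be a point of the Riemann--Zariski space of $S$. Some extension $V$ of its valuation ring maps to $\gtM_{\rm st}$. This morphism factors through an integral affine scheme $Z$ that is dominant and of finite type over $S$. By \cite{RG}, there is a blow-up $\tilde S\to S$ over which the strict transform $\tilde Z$ of $Z$ is flat. The image of $\tilde Z$ in $\tilde S$ is open and contains the center of $w$. By flatness, any valuation centered on this image has an extension centered on $\tilde Z$. So all valuations in a neighborhood of $w$ have their centers on $\gtM_{\rm st}$ in the image of $Z$. The Riemann--Zariski space is quasi-compact, hence finitely many such images cover $\gtM_{\rm st}$.

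Separatedness and properness can be tested on discrete valuation rings whose generic point lies in the dense open $U$, see \cite[Tag:0CQL]{stacks}. Existence of a lift after an extension is provided by \S\ref{valdescsec}. Two lifts become isomorphic after an extension. The isomorphism is unique because the diagonal is separated, so it descends. Finally, the stabilizers are proper and affine, hence the diagonal is finite.
\end{proof}

\subsection{Proof of Theorem~\ref{stabth}}
Let $S'$ be the normalization of $\gtM_{\rm st}$, and let $(T,C')$ be the universal family over it. By Lemma~\ref{properlem}, it remains to show that $C'\to S'$ is nodal. For this we may replace $S'$ by a chart.

Let $w$ be a point of a chart $W$ of $C'$ at which the fiber is singular. Choose functions near $w$ that restrict to \'etale coordinates on the singular locus of this fiber. They define a flat morphism $W\to\bbA^r_{S'}$ whose fibers near $w$ are nodal curves. By \cite[Tag:0CBY]{stacks}, $W$ is \'etale-locally $\Spec(\calO_B[x,y]/(xy-g))$ with $B$ smooth over $S'$. Let $b\in B$ be the image of $w$. We must show that $g$ is invertible over $U$ in a neighborhood of $b$.

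The image of $w$ in $T$ is a node, with an \'etale-local equation $uv=g_0$. Since $T$ is smooth over $U$, the function $u$ is invertible over $U$. By condition (a), we can label the branches so that on the branch $y=0$ of the fiber, $u$ vanishes only along the singular locus. Set $Z=\{g=0\}\subseteq B$. The subscheme $\{y=g=0\}$ of $W$ is a smooth curve over $Z$, and $u$ has an isolated zero at $w$ on its fiber over $b$. Hence the zero scheme of $u$ on this curve is flat over $Z$ at $w$, and its image contains every generization of $b$ in $Z$. None of these generizations can lie over $U$. So, after shrinking $B$, the scheme $Z$ has no points over $U$. \qed

\begin{exam}\label{alphaexam}
Let $S=\Spec(\mathbb F_p[a,\veps])$ and $U=\{\veps\neq0\}$, and let $C$ be the blow-up of $\bbP^1_S$ along $(z^p-a,\veps)$. Over a valuation with $|\veps|<1$, the stable model has one extra component, with coordinate $(z-a^{1/p})/\veps^{1/p}$. Translations of this component by $\alpha_p$ commute with the morphism to $C$. So $\gtM_{\rm st}$ is not Deligne--Mumford.
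\end{exam}

\section{Smooth morphisms}\label{towersec}

\subsection{The statement}
Let $A_0$ be a normal domain of finite type over $\Lambda$, with an action of a split torus $\bbT_0$, and let $\varpi\in A_0$ be a nonzero homogeneous element. In this section $S=[\Spec(A_0)/\bbT_0]$ and $U=\{\varpi\neq0\}$.

\begin{theor}\label{mainth}
Let $\mathcal E$ be the vector bundle on $S$ defined by a representation of $\bbT_0$. Let $X\subseteq\bbP(\mathcal E)$ be an integral locally closed substack such that $X_U$ is nonempty and smooth over $U$. Then there exist a normal $U$-modification $S'\to S$, a $U$-modification $\calX\to X$, and a pluri-nodal $S$-morphism $\calX\to S'$.
\end{theor}

The proof occupies the rest of the section. Set $\bbT=\bbT_0\times\bbG_m$. Then $X=[\hat X/\bbT]$, where $\hat X$ is the punctured affine cone. It is closed in a $\bbT$-invariant open $Q\subseteq\bbA^n_{A_0}$, and we choose homogeneous coordinates $x_1,\dots,x_n$. Let $c$ be the codimension of $\hat X_U$ in $Q_U$.

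\subsection{Small translations}

\subsubsection{The ideals}
Let $I\subseteq A_0[x]$ be the ideal of the closure of $\hat X$, and fix finitely many homogeneous generators of it. Let $\alpha$ run over the choices of $c$ generators and $c$ coordinates. Write $f_\alpha$ for the column of chosen generators, $M_\alpha$ for its $c\times c$ Jacobian matrix in the chosen coordinates, $M_\alpha^*$ for the adjugate matrix, and $\Delta_\alpha$ for the determinant. By smoothness, the $\Delta_\alpha$ have no common zero on $\hat X_U$. So there is $m\ge1$ such that $\veps=\varpi^m$ lies in the ideal that they generate on $\hat X$. Define homogeneous ideals of $A_0[x]$ by
$$\gta=I+(\Delta_\alpha)_\alpha+(\veps),\qquad J_\alpha=(\text{entries of }M_\alpha^*f_\alpha)+\veps\gta.$$

\subsubsection{The group}
Let $H=\bbG_a^n$ act on $\bbA^n_{A_0}$ by $x\mapsto x+\veps h$. Together with the action of $\bbT$, this gives an action of a semidirect product $G=H\rtimes\bbT$. It extends to $(\bbP^1)^n_{A_0}$, factor by factor.

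\begin{lem}\label{invlem}
The ideals $\gta$ and $J_\alpha$ are $G$-invariant.
\end{lem}
\begin{proof}
They are homogeneous, and $\gta$ is $H$-invariant because it contains $\veps$. Let $\partial f_\alpha$ be the full $c\times n$ Jacobian matrix. Substituting $x+\veps h$ for $x$ changes $M_\alpha^*f_\alpha$ by $\veps M_\alpha^*(\partial f_\alpha)h$, modulo $\veps I+(\veps^2)$. By Cramer's rule, each entry of $M_\alpha^*\partial f_\alpha$ is zero or, up to sign, a $c\times c$ minor. So the change lies in $\veps\gta[h]$.
\end{proof}

\subsection{The tower}
Set $P_i=[(\bbP^1)^i_{A_0}/G]$ for $0\le i\le n$. Each $P_i\to P_{i-1}$ is a $\bbP^1$-bundle.

\begin{lem}\label{towerlem}
For any $U$-modification $C\to P_i$ there exist a $U$-modification $\calZ\to C$, a normal $U$-modification $S_0\to P_0$, and a pluri-nodal $P_0$-morphism $\calZ\to S_0$.
\end{lem}
\begin{proof}
For $i=0$, normalize $C$. For $i>0$, Theorem~\ref{stabth} gives a nodal morphism $C'\to C_1$, where $C'\to C$ and $C_1\to P_{i-1}$ are $U$-modifications. The induction hypothesis applied to $C_1$ gives $\calZ_1\to C_1$ and $\calZ_1\to S_0$. Take $\calZ=C'\times_{C_1}\calZ_1$.
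\end{proof}

The projection $G\to\bbT_0$ and its section define morphisms $S\to P_0\to S$. Their composition is the identity, and the first of them is smooth and surjective.

\begin{lem}\label{baselem}
If $S_0\to P_0$ is a normal $U$-modification, then $S'=S_0\times_{P_0}S$ is a normal $U$-modification of $S$, and there is a smooth $S$-morphism $S_0\to S'$.
\end{lem}
\begin{proof}
The first claim is clear, and $S'\to S_0$ is smooth and surjective. The two projections from the normal stack $S'\times_{S_0}S'$ to $S'$ are $S$-morphisms. They are canonically isomorphic over $U$, where $S'=S$. Since $S'\to S$ has finite diagonal, this isomorphism extends uniquely to the whole of $S'\times_{S_0}S'$. By uniqueness it satisfies the cocycle condition. So the identity of $S'$ descends to a morphism $S_0\to S'$. It is smooth because its composition with $S'\to S_0$ is.
\end{proof}

\subsection{Transversality}\label{transsec}
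The ideals $\gta$ and $J_\alpha$ contain $\veps^2$. By Lemma~\ref{invlem}, the schematic closures of their zero schemes define closed substacks of $P_n$ disjoint from $U$. Let $C\to P_n$ be the blow-up of the product of their ideals. Apply Lemmas~\ref{towerlem} and \ref{baselem} to obtain $\calZ\to S_0\to S'$.

The morphism $[Q/\bbT]\to P_n$ is smooth, so $\calY=\calZ\times_{P_n}[Q/\bbT]$ is a $U$-modification of $[Q/\bbT]$. Let $\calX$ be the closure of $X_U$ in $\calY$. It is a $U$-modification of $X$. The following proposition shows that the composition $\calX\to\calZ\to S_0\to S'$ is pluri-nodal, and so completes the proof of Theorem~\ref{mainth}.

\begin{prop}
The morphism $\calX\to\calZ$ is smooth.
\end{prop}
\begin{proof}
We work over a chart $\Spec(A)\to\calZ$ whose morphism to $P_n$ is given by a homomorphism $A_0\to A$ and a point $x_0\in\bbA^n(A)$. Such charts cover the image of $\calY$. The ring $A$ is normal. The pullback $Y$ of $\calY$ is the open subscheme of $\Spec(A[h_1,\dots,h_n])$ on which $x=x_0+\veps h$ lies in $Q$. By construction, $\gta$ and all $J_\alpha$ generate invertible ideals on $Y$. Let $X_A\subseteq Y$ be the pullback of $\calX$. The function $\veps$ is not a zero divisor on $X_A$. Over $U$, the scheme $X_A$ is smooth over $A$ and has codimension $c$.

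Fix $y\in X_A$. The restriction of $\gta$ to $X_A$ is generated by the $\Delta_\alpha$, by the choice of $\veps$. A local generator of $\gta$ on $Y$ divides $\veps$, so it is not a zero divisor on $X_A$. It follows that some $\Delta=\Delta_\alpha$ generates $\gta\calO_{Y,y}$. The restriction of $J_\alpha$ to $X_A$ is generated at $y$ by $\veps\Delta$. By the same argument, $\veps\Delta$ generates $J_\alpha\calO_{Y,y}$. Hence there is a column $g$ of $c$ regular functions near $y$ such that
$$\veps\Delta\, g=M_\alpha^*f_\alpha.$$
Since $\Delta$ divides $\veps$, the functions $g$ vanish on $X_A$.

Differentiate this identity with respect to the $c$ coordinates $h_j$ chosen by $\alpha$. Use $\partial/\partial h_j=\veps\,\partial/\partial x_j$ on the right, and restrict to $X_A$, where $g$ and $f_\alpha$ vanish. We get
$$\veps\Delta\,\frac{\partial g}{\partial h}=\veps M_\alpha^*M_\alpha=\veps\Delta\cdot{\rm Id}\qquad\text{on }X_A.$$
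Thus $\partial g/\partial h$ is the identity matrix at $y$. So the scheme $Z=\{g=0\}$ is smooth over $A$ near $y$, of codimension $c$, and in particular it is normal. Over $U$, its closed subscheme $X_A$ is smooth of the same relative dimension. Therefore $X_A$ is a union of irreducible components of $Z$, and so $X_A=Z$ near $y$.
\end{proof}

\section{The main theorems}\label{lastsec}

\subsection{Semistable reduction}

\begin{theor}\label{ssth}
Let $K$ be a complete discretely valued field and $X$ a smooth projective $K$-scheme. There exist a finite extension $L/K$ and a proper $\calO_L$-stack $\calX$ with finite diagonal and generic fiber $X_L$, such that $\calX$ is covered by charts that are smooth over schemes
$$\Spec(\calO_L[x_1,\dots,x_r]/(x_1\cdots x_r-\pi_L)),$$
where $\pi_L$ is a uniformizer. One can choose $\calX$ to dominate any given flat projective model of $X$.
\end{theor}
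\begin{proof}
Take $\Lambda=A_0=\calO_K$ with the trivial torus, and let $\varpi$ be a uniformizer. Apply Theorem~\ref{mainth} to each irreducible component of a flat projective model. Pass to a common normal modification $S'$ of the bases and take the disjoint union. We obtain a proper pluri-nodal morphism $\calX_1\to S'$ with finite diagonal and generic fiber $X$. Since $S'$ has a finite cover by a scheme, there is a finite extension $K'/K$ with an $\calO_K$-morphism $\Spec(\calO_{K'})\to S'$. Pull $\calX_1$ back along it and apply Lemma~\ref{torlem}. The result is a regular log smooth model $\calX_2$ over $\calO_{K'}$, whose special fiber $\sum_{i=1}^sm_iD_i$ is supported on a strict normal crossings divisor.

The rest is the toric argument of \cite{KKMS}. The $D_i$ define a morphism
$$\calX_2\to[\bbA^s/\bbG_m^s]\times_{[\bbA^1/\bbG_m]}\Spec(\calO_{K'}).$$
It is strict and log smooth, hence smooth. By \cite[Chapter~III, Theorem~4.1]{KKMS}, there is $e\ge1$ such that $\{v\in\mathbb R^s_{\ge0}:\sum m_iv_i=e\}$ is a lattice polytope with a projective unimodular triangulation. Set $L=K'(\pi_{K'}^{1/e})$. The triangulation defines a projective modification of the base change of the target to $\calO_L$. This modification is semistable and is an isomorphism on generic fibers. Its pullback to $\calX_2\otimes\calO_L$ is the required model.
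\end{proof}

\subsection{Resolution of singularities}

\begin{theor}\label{resth}
Let $X$ be an integral quasi-projective $\Lambda$-scheme, and $X^\circ\subseteq X$ a dense open that is smooth over $\Lambda$. There exists an $X^\circ$-modification $\calX\to X$ such that $\calX$ is regular and $\calX\setminus X^\circ$ is a strict normal crossings divisor.
\end{theor}
\begin{proof}
After a blow-up, $X\setminus X^\circ$ is the support of an effective Cartier divisor $D$. It defines a morphism $X\to S=[\bbA^1_\Lambda/\bbG_m]$, and the preimage of the open substack $U=\Spec(\Lambda)$ is $X^\circ$. Choose a very ample line bundle $\mathcal L$ such that $\mathcal L(D)$ is globally generated. Sections of $\mathcal L$ defining an immersion, together with generating sections of $\mathcal L(D)$, define an $S$-morphism $X\to\bbP(\mathcal E)$, where $\mathcal E$ is a sum of characters. This morphism is an immersion. Indeed, its pullback to $\bbA^1$ has as source the $\bbG_m$-torsor of $\calO(D)$. The first set of sections embeds the base of this torsor, and the second set supplies fiber coordinates. Thus Theorem~\ref{mainth} gives a pluri-nodal morphism $\calX_1\to S'$.

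It remains to resolve the base. Let $S''$ be any normal $U$-modification of $S$. Its pullback to $\bbA^1_\Lambda$ has a finite cover by an integral scheme that is generically finite over $\bbA^1_\Lambda$. So all points of $S''$ have codimension at most two. In other words, the local ring of a chart at a generic point of the preimage of any point has dimension at most two. In particular, the singular locus of $S''$ consists of finitely many closed points.

Starting with $S'$, repeatedly blow up the reduced singular locus and normalize. This commutes with passing to charts. It terminates by Lipman's theorem \cite{Lip}, applied to the two-dimensional excellent local rings just described. Then repeatedly blow up the points at which the reduced complement of $U$ does not have normal crossings. This terminates by embedded resolution of curves in regular excellent surfaces. We obtain a regular $U$-modification $S''\to S'$ with normal crossings boundary. Now apply Lemma~\ref{torlem} to $\calX_1\times_{S'}S''\to S''$.
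\end{proof}

Applying the theorem to a projective closure gives the following strengthening of Nagata's theorem for smooth schemes.

\begin{cor}
Every smooth quasi-projective $\Lambda$-scheme is the complement of a strict normal crossings divisor in a regular proper $\Lambda$-stack with finite diagonal. If $\Lambda$ is a perfect field, this stack is smooth.
\end{cor}

\subsection{Families}

\begin{theor}\label{famth}
Let $S$ be a normal integral quasi-projective $\Lambda$-scheme, $U\subseteq S$ a dense open, and $X\subseteq\bbP^n_U$ a closed subscheme that is smooth over $U$. There exist a normal $U$-modification $S'\to S$ and a proper pluri-nodal morphism $\calX\to S'$ with finite diagonal whose restriction to $U$ is $X\to U$.
\end{theor}
\begin{proof}
As in the proof of Theorem~\ref{ssth}, we may assume that $X$ is connected. After a normalized blow-up, $S\setminus U$ is the support of an effective Cartier divisor $D$. The $\bbG_m^2$-torsor over $S$ defined by $\calO(D)$ and an ample line bundle is quasi-affine. So it is an invariant open in $\Spec(A_0)$, where $A_0$ is a finitely generated normal $\bbZ^2$-graded domain containing the equation $\varpi$ of $D$. Thus $S$ is open in $[\Spec(A_0)/\bbG_m^2]$. Apply Theorem~\ref{mainth} to the closure of $X$ in $\bbP^n_S$, and restrict the result to $S$.
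\end{proof}

\end{document}
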